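\documentclass{amsart}
\usepackage{amssymb}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\cH}{\mathcal{H}^{d}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title[Two weight inequalities for harmonic measures]{A two weight theorem for singular integrals and the harmonic measures of arbitrary disjoint domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega^{+}$ and $\Omega^{-}$ be disjoint domains in $\mathbb{R}^{n}$, $n\geq2$, containing the balls $B(p^{\pm},\delta)$, and let $\omega^{\pm}$ be their harmonic measures with poles $p^{\pm}$. We prove that every singular integral $T$ with a smooth odd kernel of size $|x|^{1-n}$ satisfies
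\begin{equation*}
\Vert T_{\ast}(f\omega^{+})\Vert_{L^{2}(\omega^{-})}\leq C\delta^{1-n}\Vert f\Vert_{L^{2}(\omega^{+})},
\end{equation*}
where $T_{\ast}$ is the maximal truncation, and that principal values exist $\omega^{-}$-almost everywhere. Nothing else is assumed about the domains, and $C$ does not depend on them. The measures may be nondoubling, mutually singular, and of dimension different from $n-1$. The statement fails in $L^{p}$ for every $p\neq2$. For the vector Riesz transform we also obtain the two weight Sobolev inequality from $W^{s}(\omega^{+})$ to $W^{s}(\omega^{-})$ for all $0<s<1$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The two weight problem for a singular integral $T$ asks for which measures $\sigma$ and $\omega$ the map $f\mapsto T(f\sigma)$ is bounded from $L^{2}(\sigma)$ to $L^{2}(\omega)$. For the Hilbert transform, the $T1$ characterization predicted by Nazarov, Treil and Volberg was proved in \cite{LaSaShUr}, \cite{Lac} and \cite{Hyt}. In higher dimensions side conditions were needed for a long time. For instance, Sawyer and Wick \cite{SaWi} obtained a $T1$ theorem on weighted Sobolev spaces of small order for doubling measures, with an additional pivotal condition for kernels other than those of Riesz. Very recently Li, Shen, Volberg and Wick \cite{LiShVoWi} proved the $L^{2}$ theorem for the classical Riesz transform and arbitrary measures; see \cite{LiSaShWi} for $L^{p}$. All of these theorems reduce the norm inequality to testing conditions, in which the singular integral is still present. They do not tell us which of the singular, nondoubling pairs of measures occurring in analysis satisfy the inequality.

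We show here that one of the most studied of these pairs, the two harmonic measures of an interface, \emph{always} satisfies it, for \emph{every} smooth odd kernel of codimension one, and with a universal constant. To state the result, fix $n\geq2$ and put $d=n-1$. An \emph{odd Calder\'{o}n-Zygmund kernel} is a function $K$ on $\mathbb{R}^{n}\setminus\{0\}$ with
\begin{equation}
K(-x)=-K(x),\qquad|\nabla^{j}K(x)|\leq C_{j}|x|^{-d-j},\quad0\leq j<\infty.\label{kernel}
\end{equation}
In the language of \cite{SaWi} these are fractional kernels of order one. The main example is the vector Riesz kernel $\mathbf{K}(x)=c_{n}x/|x|^{n}$, normalized to be the gradient of the fundamental solution of $\Delta$. In the plane it is essentially the Cauchy kernel. For a finite signed measure $\nu$ set
\begin{equation*}
T_{\ast}\nu(y)\equiv\sup_{t>0}\Big|\int_{|x-y|\geq t}K(y-x)\,d\nu(x)\Big|,\qquad M\nu(y)\equiv\sup_{t>0}\frac{|\nu|(B(y,t))}{t^{d}}.
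\end{equation*}
A domain is a connected open set. Its harmonic measure is regarded as a measure on $\mathbb{R}^{n}$, of mass at most one.

\begin{theorem}[Two weight theorem for harmonic measures]
\label{main}Let $\Omega^{+},\Omega^{-}\subset\mathbb{R}^{n}$ be disjoint domains with $B(p^{\pm},\delta)\subset\Omega^{\pm}$, and let $\omega^{\pm}$ be the harmonic measure of $\Omega^{\pm}$ with pole $p^{\pm}$. If $K$ satisfies \eqref{kernel}, then for all $f\in L^{2}(\omega^{+})$,
\begin{equation}
\Vert T_{\ast}(f\omega^{+})\Vert_{L^{2}(\omega^{-})}+\Vert M(f\omega^{+})\Vert_{L^{2}(\omega^{-})}\leq C\delta^{-d}\Vert f\Vert_{L^{2}(\omega^{+})},\label{main ineq}
\end{equation}
where $C$ depends only on $n$ and the constants in \eqref{kernel}. Moreover, the principal value
\begin{equation*}
\lim_{t\rightarrow0}\int_{|x-y|\geq t}K(y-x)f(x)\,d\omega^{+}(x)
\end{equation*}
exists for $\omega^{-}$-almost every $y$.
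\end{theorem}

If the interface is a Lipschitz graph, with Poisson kernels $k^{\pm}$ on its two sides, then \eqref{main ineq} gives
\begin{equation*}
\int T_{\ast}(g\,dS)^{2}\,k^{-}\,dS\leq C\delta^{-2d}\int g^{2}\,\frac{dS}{k^{+}}.
\end{equation*}
This is a weighted form of the theorem of Coifman, McIntosh and Meyer \cite{CoMcMe} in which the Lipschitz constant has disappeared. In general the interface need not be rectifiable or have finite area. The measures $\omega^{\pm}$ need not be doubling, they can be mutually singular \cite{BiCaGaJo}, and their dimensions can be larger or smaller than $d$ \cite{LeVeVo}.

Theorem \ref{main} comes from a local statement about subharmonic functions. As usual we write $|E|_{\mu}=\mu(E)$.

\begin{definition}
A \emph{two-phase pair} in an open set $U$ consists of two continuous nonnegative subharmonic functions $u,v$ on $U$ with $uv=0$. We put $\sigma=\Delta u$ and $\omega=\Delta v$, and define the \emph{Muckenhoupt ratio} of a ball $B=B(x,r)\subset U$ by
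\begin{equation*}
A_{2}(B)=A_{2}(x,r)\equiv\frac{|B|_{\sigma}|B|_{\omega}}{r^{2d}}.
\end{equation*}
\end{definition}

\begin{theorem}[One Muckenhoupt ratio controls the norm]
\label{local}Let $(u,v)$ be a two-phase pair in $2B$, and let $K$ satisfy \eqref{kernel}. Then for $f$ supported in $B$,
\begin{equation}
\Vert T_{\ast}(f\sigma)\Vert_{L^{2}(\one_{B}\omega)}+\Vert M(f\sigma)\Vert_{L^{2}(\one_{B}\omega)}\leq C\sqrt{A_{2}(2B)}\,\Vert f\Vert_{L^{2}(\sigma)},\label{local ineq}
\end{equation}
with $C$ as in Theorem \ref{main}. Conversely, for the Riesz kernel the best constant in the bound for $T_{\ast}$ is at least $c_{n}\sqrt{A_{2}(B)}$.
\end{theorem}

Next we turn to Sobolev norms. Let $\mathcal{D}_{k}$ be the set of dyadic cubes of side length $2^{-k}$. For any finite measure $\mu$ and $0<s<1$, define
\begin{equation*}
\Vert f\Vert_{W^{s}(\mu)}^{2}\equiv\Vert f\Vert_{L^{2}(\mu)}^{2}+\sum_{k=0}^{\infty}4^{ks}\sum_{Q\in\mathcal{D}_{k}}\inf_{c}\int_{3Q}|f-c|^{2}d\mu.
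\end{equation*}
For a doubling measure, the same formula gives the inhomogeneous version of the norm used in \cite{SaWi}. For bounded Lipschitz $f$ put
\begin{equation}
\mathbf{R}f(y)\equiv f(y)\mathbf{K}(y-p^{+})+\int\mathbf{K}(y-x)\,[f(x)-f(y)]\,d\omega^{+}(x).\label{trace}
\end{equation}
If $y\in\Omega^{-}$, then $\mathbf{K}(y-\cdot)$ is harmonic in $\Omega^{+}$ and \eqref{trace} equals $\mathbf{K}\ast(f\omega^{+})(y)$. So \eqref{trace} is the natural boundary value of the Riesz transform from the side of $\Omega^{-}$.

\begin{theorem}[Sobolev inequality]
\label{sobolev}Let $\Omega^{\pm}$ be as in Theorem \ref{main} with $\delta=1$, and let $0<s<1$. For every bounded Lipschitz function $f$, the integral in \eqref{trace} converges absolutely $\omega^{-}$-almost everywhere, and
\begin{equation*}
\Vert\mathbf{R}f\Vert_{W^{s}(\omega^{-})}\leq C_{n,s}\Vert f\Vert_{W^{s}(\omega^{+})}.
\end{equation*}
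\end{theorem}

There is also a one weight consequence. Write $\sqrt{\omega^{+}\omega^{-}}$ for the measure $\sqrt{k^{+}k^{-}}\,d\pi$, where $\pi=\omega^{+}+\omega^{-}$ and $k^{\pm}=d\omega^{\pm}/d\pi$.

\begin{corollary}
\label{hellinger}In the setting of Theorem \ref{main}, the measure $\mu=\sqrt{\omega^{+}\omega^{-}}$ satisfies $|B(x,r)|_{\mu}\leq C\delta^{-d}r^{d}$ for all balls, and $\Vert T_{\ast}(g\mu)\Vert_{L^{2}(\mu)}\leq C\delta^{-d}\Vert g\Vert_{L^{2}(\mu)}$.
\end{corollary}

The closest earlier work concerns the two-phase problem for harmonic measure. The bound $|B|_{\omega^{+}}|B|_{\omega^{-}}\lesssim r^{2d}$ is due in the plane to Beurling (see \cite{BiCaGaJo}). In higher dimensions, bounds of this kind were derived from the monotonicity formula of Alt, Caffarelli and Friedman \cite{AlCaFr} by Kenig, Preiss and Toro \cite{KePrTo}, and by Azzam, Mourgoglou, Tolsa and Volberg \cite{AzMoTo}, \cite{AzMoToVo}. The papers \cite{AzMoTo}, \cite{AzMoToVo} and \cite{AzMoTo2} go on to bound the Riesz transform with respect to a \emph{single} harmonic measure, restricted to a suitable piece of a set where $\omega^{+}$ and $\omega^{-}$ are mutually absolutely continuous. For simply connected planar domains and the Cauchy kernel, an $L^{2}$ bound without maximal truncations can be extracted, by exponentiation, from the Grunsky inequalities for nonoverlapping conformal maps \cite{Leb}, and we claim no novelty for that case. We know of no earlier inequality of the form \eqref{main ineq} for general domains when $n\geq3$, or for general kernels in any dimension.

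\begin{remark}
The exponent $2$ in Theorem \ref{main} cannot be replaced by any other; see the Appendix. The bound for $M$ and its dual imply the pivotal conditions, so these hold automatically for harmonic measures. Theorem \ref{sobolev} concerns this class of measures only, and does not address the problem in \cite{SaWi} of a Sobolev $T1$ theorem for all measures. Our proof uses \cite{CoMcMe}, and so is not a new proof of that theorem.
\end{remark}

\begin{problem}
For which uniformly elliptic operators does Theorem \ref{main} hold with elliptic measures in place of harmonic measures?
\end{problem}

No $T1$ theorem is used below. The proof has four main steps.

\begin{enumerate}
\item The Muckenhoupt ratio of a two-phase pair is almost increasing in the radius. Hence the part of the operator living below the scale at which the ratio has become small can be absorbed. Sorting cubes by this ratio is familiar from \cite{LaPeRe}, and stopping on a drop of the Alt-Caffarelli-Friedman functional from \cite{AlKrNe2}.

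\item At all but boundedly many of the remaining scales, $u$ and $v$ are close to linear functions on complementary half spaces. This rests on the stability theorem of Allen, Kriventsov and Neumayer \cite{AlKrNe}. It gives a corona decomposition, in the spirit of \cite{DaSe}, whose tops have bounded overlap.

\item In each corona we build a uniformly rectifiable surface and an $A_{2}$ weight $w$ on it, such that $\sigma$ is a Carleson measure for $w$ and $\omega$ is a Carleson measure for $1/w$. The \emph{lower} bound for the Muckenhoupt ratio is what controls the area of the surface. The two weight inequality then becomes a one weight inequality.

\item For Theorem \ref{sobolev} we adapt Lemari\'{e}'s argument \cite{Lem} for operators with $T1=0$. The required cancellation is the identity relating $\mathbf{K}\ast\omega^{+}$ to the Green function, used in the two-phase setting in \cite{BoHo}, \cite{AzMoTo} and \cite{PrTo}.
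\end{enumerate}

\section{Preliminaries: two-phase pairs and the Muckenhoupt ratio}

Balls are open. Unless otherwise stated, implicit constants depend only on $n$ and the constants in \eqref{kernel}. For a ball $B=B(x,r)$ we write
\begin{equation*}
a(B)=a(x,r)\equiv\frac{1}{r}\sup_{B}u,\qquad b(B)=b(x,r)\equiv\frac{1}{r}\sup_{B}v.
\end{equation*}

\subsection{Potential estimates}

The first lemma does not require continuity.

\begin{lemma}
\label{potential}Let $B$ have radius $r$, and let $u,v$ be bounded nonnegative subharmonic functions in $2B$ with $uv=0$ almost everywhere. With $\sigma=\Delta u$ and $\omega=\Delta v$ we have
\begin{gather}
|B|_{\sigma}\lesssim r^{d}a(2B),\qquad|B|_{\omega}\lesssim r^{d}b(2B),\label{pot1}\\
r^{d}a(B)b(B)\lesssim|2B|_{\sigma}\,b(2B),\label{pot2}\\
a(B)b(B)\lesssim A_{2}(2B).\label{pot3}
\end{gather}
\end{lemma}

\begin{proof}
Take $r=1$. For \eqref{pot1}, test $\Delta u$ and $\Delta v$ against a bump function. Let $h_{u}$ be the least harmonic majorant of $u$ in $2B$, and let $m_{u}$ be its value at the center. By Harnack's inequality $h_{u}\approx m_{u}$ on $\frac{3}{2}B$. The function $h_{u}-u$ is the Green potential of $\sigma$ in $2B$, so its integral over $2B$ is at most $C|2B|_{\sigma}$. If $Z_{u}$ is the Lebesgue measure of $\{u=0\}\cap\frac{3}{2}B$, and $m_{v},Z_{v}$ are defined in the same way, it follows that
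\begin{equation*}
m_{u}Z_{u}\lesssim|2B|_{\sigma},\qquad m_{v}Z_{v}\lesssim|2B|_{\omega}.
\end{equation*}
By the mean value inequality, $\sup_{B}v\lesssim\int_{\frac{3}{2}B}v\lesssim m_{v}Z_{u}$. Therefore
\begin{equation*}
a(B)b(B)\lesssim m_{u}Z_{u}m_{v}\lesssim|2B|_{\sigma}\,m_{v}.
\end{equation*}
This gives \eqref{pot2}, since $m_{v}\leq\sup_{2B}v$. Finally $Z_{u}+Z_{v}\gtrsim1$, so in proving the symmetric inequality \eqref{pot3} we may assume $Z_{v}\gtrsim1$. Then $m_{v}\lesssim|2B|_{\omega}$.
\end{proof}

\subsection{Almost monotonicity}

For a two-phase pair set
\begin{equation*}
\Phi(z,r)\equiv\frac{1}{r^{2}}\Big(\int_{B(z,r)}\frac{|\nabla u|^{2}\,dx}{|x-z|^{n-2}}\int_{B(z,r)}\frac{|\nabla v|^{2}\,dx}{|x-z|^{n-2}}\Big)^{1/2}.
\end{equation*}
The rescaling $u\mapsto u(z+r\,\cdot)/r$, $v\mapsto v(z+r\,\cdot)/r$ preserves $a$, $b$, $A_{2}$ and $\Phi$. We write $t^{\pm}=\max(\pm t,0)$.

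\begin{theorem}[{\cite{AlCaFr}, \cite[Theorem 1.3]{AlKrNe}}]
\label{ACF}Let $(u,v)$ be a two-phase pair in a neighbourhood of $\overline{B(0,2)}$. Then $\Phi(0,r)$ is nondecreasing for $0<r\leq1$. If $0<\kappa\leq\frac{1}{2}$ and $\Phi(0,\kappa)>0$, there are $\alpha,\beta>0$ and a unit vector $e$ such that
\begin{equation*}
\int_{\kappa<|x|<1}|u-\alpha(x\cdot e)^{+}|^{2}+|v-\beta(x\cdot e)^{-}|^{2}\,dx\leq C_{n}\log\frac{\Phi(0,1)}{\Phi(0,\kappa)}\int_{B(0,1)}(u^{2}+v^{2})\,dx.
\end{equation*}
\end{theorem}

\begin{lemma}
\label{monotone}Let $(u,v)$ be a two-phase pair in $B(z,R)$. Then for $r\leq R/8$,
\begin{equation}
A_{2}(z,r/4)\lesssim\Phi(z,r)\lesssim a(z,2r)\,b(z,2r)\lesssim A_{2}(z,4r),\label{compare}
\end{equation}
and for all $r\leq R$,
\begin{equation}
A_{2}(z,r)\lesssim A_{2}(z,R).\label{mono}
\end{equation}
\end{lemma}

\begin{proof}
Let $\bar{u},\bar{v}$ be the Lebesgue averages over $B=B(z,r)$. By \eqref{pot1} and the mean value inequality, $A_{2}(z,r/4)\lesssim r^{-2}\bar{u}\bar{v}$. Since $uv=0$, the Poincar\'{e} inequality gives
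\begin{equation*}
\bar{u}\bar{v}=-\frac{1}{|B|}\int_{B}(u-\bar{u})(v-\bar{v})\,dx\lesssim r^{2}\Phi(z,r).
\end{equation*}
The middle inequality in \eqref{compare} is the standard one, obtained by testing $2|\nabla u|^{2}\leq\Delta(u^{2})$ against $|x-z|^{2-n}$ times a cutoff. The last one is \eqref{pot3}. Inequality \eqref{mono} is trivial for $r\geq R/32$. For smaller $r$ we have $A_{2}(z,r)\lesssim\Phi(z,4r)\leq\Phi(z,R/8)\lesssim A_{2}(z,R)$.
\end{proof}

\subsection{Flat balls}

\begin{definition}
Let $(u,v)$ be a two-phase pair in $U$, and let $\Lambda\geq1$ and $\varepsilon>0$. A ball $B$ of radius $r$ is $(\Lambda,\varepsilon)$\emph{-flat} if $\Lambda B\subset U$, and there are $\alpha,\beta>0$ and an affine function $L$, with $|\nabla L|=1$ and with a zero in $B$, such that
\begin{equation*}
\frac{1}{|\Lambda B|}\int_{\Lambda B}\Big|\frac{u}{\alpha}-L^{+}\Big|^{2}+\Big|\frac{v}{\beta}-L^{-}\Big|^{2}\,dx\leq\varepsilon^{2}r^{2}.
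\end{equation*}
\end{definition}

\begin{lemma}
\label{flat}Given $\Lambda\geq1$ and $0<\theta,\eta<1$, there is $\varepsilon>0$ such that the following hold for every $(\Lambda,\varepsilon)$-flat ball $B$ of radius $r$. Here $B^{\prime}=B(y,r^{\prime})$ is any ball with $r^{\prime}\geq\theta r$ and $4B^{\prime}\subset\Lambda B$, and the implicit constants depend only on $n$.
\begin{enumerate}
\item If $|L(y)|\leq r^{\prime}/2$, then $|B^{\prime}|_{\sigma}\approx\alpha(r^{\prime})^{d}$ and $|B^{\prime}|_{\omega}\approx\beta(r^{\prime})^{d}$.
\item If $|L(y)|\geq4r^{\prime}$, then $A_{2}(B^{\prime})\leq\eta\alpha\beta$.
\item Let $I\subset\Lambda B$ be a cube with $\ell(I)\geq\theta r$. If $L\geq\theta r$ on $I$, then $u>0$ on more than half of $I$. If $L\leq-\theta r$ on $I$, then $v>0$ on more than half of $I$.
\item On $\frac{\Lambda}{2}B$ we have $u\lesssim\Lambda\alpha r$ and $v\lesssim\Lambda\beta r$.
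\end{enumerate}
\end{lemma}

\begin{proof}
If $\psi$ is a standard bump function adapted to $2B^{\prime}$, then
\begin{equation*}
\frac{1}{\alpha}\int\psi\,d\sigma=\int\frac{u}{\alpha}\,\Delta\psi\,dx=\int_{\{L=0\}}\psi\,d\cH+O_{\Lambda,\theta}(\varepsilon r^{d}),
\end{equation*}
and similarly for $\omega$. Taking first $\one_{\frac{3}{4}B^{\prime}}\leq\psi\leq\one_{B^{\prime}}$ and then $\one_{B^{\prime}}\leq\psi\leq\one_{2B^{\prime}}$ gives (1). In (2), suppose for example that $L\geq0$ on $4B^{\prime}$. The mean value inequality gives $b(2B^{\prime})\leq C_{\Lambda,\theta}\varepsilon\beta$ and $a(2B^{\prime})\leq C_{\Lambda,\theta}\alpha$, and we apply \eqref{pot1}. Part (3) follows from Chebyshev's inequality, and (4) from the mean value inequality.
\end{proof}

\begin{lemma}[Packing Lemma]
\label{packing}Let $(u,v)$ be a two-phase pair in $B(x,R_{0})$, and let $\Lambda\geq1$ and $\varepsilon,\lambda,r_{0}>0$. Suppose that for each $k$ in a finite set $\mathcal{I}\subset\mathbb{Z}$ there is a ball $B_{k}\ni x$, of radius $r_{k}=2^{-k}r_{0}\leq R_{0}/(16\Lambda)$, that is not $(\Lambda,\varepsilon)$-flat and satisfies $A_{2}(B_{k})\geq\lambda A_{2}(x,R_{0})>0$. Then $\#\mathcal{I}\leq C(n,\Lambda,\varepsilon,\lambda)$.
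\end{lemma}

\begin{proof}
Normalize $A_{2}(x,R_{0})=1$ and let $m=\max\mathcal{I}$. Since $B_{m}\subset B(x,2r_{m})$, monotonicity and \eqref{compare} give
\begin{equation*}
\lambda\lesssim\Phi(x,r)\lesssim1,\qquad8r_{m}\leq r\leq R_{0}/8.
\end{equation*}
Let $0<\kappa\leq\frac{1}{4}$ and $R_{k}=2\Lambda r_{k}$. The intervals $[\kappa R_{k},R_{k}]$ have overlap $O(\log\frac{1}{\kappa})$, and $\log\Phi(x,\cdot)$ is monotone. So all but $C(n,\kappa,\lambda)$ of the indices $k\in\mathcal{I}$ satisfy
\begin{equation*}
\kappa R_{k}\geq8r_{m}\qquad\text{and}\qquad\log\frac{\Phi(x,R_{k})}{\Phi(x,\kappa R_{k})}\leq\kappa.
\end{equation*}
We show that no such index exists if $\kappa$ is small.

For such a $k$ we have $a(x,R_{k})b(x,R_{k})\lesssim1$ by \eqref{pot3} and \eqref{mono}. On the other hand,
\begin{equation*}
a(x,R_{k}/2)\,b(x,R_{k}/2)\gtrsim\Phi(x,R_{k}/4)\gtrsim\lambda.
\end{equation*}
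Rescale $B(x,R_{k})$ to $B(0,1)$, and multiply $u$ and $v$ by constants so that each has supremum one there. Then each has supremum $\gtrsim\lambda$ on $B(0,\frac{1}{2})$, and hence norm $\gtrsim\lambda$ in $L^{2}(B(0,1))$. Theorem \ref{ACF} provides $\alpha,\beta,e$ for which the integral over the annulus is $O(\kappa)$. In particular $\alpha,\beta\lesssim1$, so the integral over the whole unit ball is also $O(\kappa)$. For small $\kappa$ this forces $\alpha,\beta\gtrsim\lambda$. Thus
\begin{equation*}
\int_{B(0,1)}\Big|\frac{u}{\alpha}-(y\cdot e)^{+}\Big|^{2}+\Big|\frac{v}{\beta}-(y\cdot e)^{-}\Big|^{2}\,dy\lesssim\frac{\kappa}{\lambda^{2}}.
\end{equation*}
Since $x\in B_{k}$ and $\Lambda B_{k}\subset B(x,R_{k})$, the ball $B_{k}$ is $(\Lambda,\varepsilon)$-flat once $\kappa$ is small enough. This is a contradiction.
\end{proof}

\section{Preliminaries: truncations and singular integrals on surfaces}

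Fix a smooth radial function $\varphi\geq0$ of integral one, supported in $\{\frac{1}{2}\leq|x|\leq1\}$. Put $\varphi_{t}=t^{-n}\varphi(\cdot/t)$, $\chi(r)=\int_{|x|<r}\varphi$, and $K_{t}(x)=\chi(|x|/t)K(x)$. Define
\begin{equation*}
T_{t}\nu\equiv K_{t}\ast\nu,\qquad M_{t}\nu(y)\equiv t^{-d}|\nu|(B(y,t)),\qquad S_{t}\nu\equiv|T_{t}\nu|+M_{t}\nu.
\end{equation*}
Smooth and sharp truncations differ by $O(M_{t}\nu)$, so $\sup_{t}S_{t}\nu\approx T_{\ast}\nu+M\nu$. For $t<t^{\prime}$, the value $(T_{t}-T_{t^{\prime}})\nu(y)$ depends only on the restriction of $\nu$ to $B(y,t^{\prime})$. If $|y-y^{\prime}|\lesssim t\approx t^{\prime}$, then $|K_{t}(y-x)-K_{t^{\prime}}(y^{\prime}-x)|\lesssim t(t+|x-y|)^{-d-1}$, and therefore
\begin{equation}
|T_{t}\nu(y)-T_{t^{\prime}}\nu(y^{\prime})|\lesssim\sup_{r\geq t}M_{r}\nu(y).\label{shift}
\end{equation}

The oddness of $K$ is used only through the following known result.

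\begin{theorem}
\label{david}Let $D\subset\mathbb{R}^{n}$ be bounded and open, with boundary $\Sigma$. Suppose that for all $y\in\Sigma$ and $0<r\leq\diam\Sigma$ we have $\cH(\Sigma\cap B(y,r))\leq C_{0}r^{d}$, and that each of $B(y,r)\cap D$ and $B(y,r)\setminus\overline{D}$ contains a ball of radius $r/C_{0}$. Then $\cH(\Sigma\cap B(y,r))\approx r^{d}$ for these balls, and for every finite signed measure $\nu$ on $\mathbb{R}^{n}$,
\begin{equation}
\cH\big(\{y\in\Sigma:\sup_{t>0}|T_{t}\nu(y)|>s\}\big)\lesssim\frac{\Vert\nu\Vert}{s},\qquad s>0,\label{weak}
\end{equation}
with constants depending also on $C_{0}$.
\end{theorem}

Indeed, the lower bound for $\cH$ follows by projection, and $\Sigma$ contains big pieces of Lipschitz graphs by \cite{DaJe}. So $T$ is bounded on $L^{2}(\Sigma)$ by David's extension of \cite{CoMcMe}; see \cite{Dav}, \cite{DaSe}. The weak type bound for measures then follows from \cite{NaTrVo}; see also \cite[Chapter 2]{Tol}. We call the two balls in the hypothesis \emph{corkscrew balls}.

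\section{Reduction of the proof to coronas}

In this section and the next we prove \eqref{local ineq}. Fix $t_{0}>0$. Let $\mathfrak{N}$ be the least constant such that
\begin{equation*}
\Big\Vert\sup_{t\geq t_{0}r}S_{t}(f\sigma)\Big\Vert_{L^{2}(\one_{B}\omega)}\leq\mathfrak{N}\sqrt{A_{2}(2B)}\,\Vert f\Vert_{L^{2}(\sigma)}
\end{equation*}
for all balls $B=B(x,r)$, all two-phase pairs in $2B$, all $f$ supported in $B$, and all kernels with the given constants in \eqref{kernel}. The Cauchy-Schwarz inequality shows that $\mathfrak{N}\lesssim t_{0}^{-d}<\infty$. We must bound $\mathfrak{N}$ independently of $t_{0}$.

We may assume $B=B(0,1)$ and $A_{2}(2B)=1$, and we write $\nu=f\sigma$. By \eqref{mono},
\begin{equation}
A_{2}(x,r)\lesssim1,\qquad|x|\leq\tfrac{3}{2},\quad0<r\leq\tfrac{1}{2}.\label{upper}
\end{equation}

\subsection{Absorbing the small Muckenhoupt ratios}

For $0<\lambda<1$ define the $1$-Lipschitz function
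\begin{equation*}
\rho(x)\equiv\min\Big\{\tfrac{1}{4},\ \inf\big\{|x-y|+r:|y|\leq\tfrac{3}{2},\ 0<r\leq\tfrac{1}{2},\ A_{2}(y,r)>\lambda\big\}\Big\}.
\end{equation*}
For $x\in B$ we have
\begin{equation}
A_{2}(x,r)\leq\lambda\ \text{ if }r<\rho(x),\qquad A_{2}(x,2r)\gtrsim\lambda\ \text{ if }\rho(x)<r\leq\tfrac{1}{4}.\label{rho}
\end{equation}
The first statement is immediate. For the second, choose $y,r^{\prime}$ with $|x-y|+r^{\prime}<r$ and $A_{2}(y,r^{\prime})>\lambda$, and note that $A_{2}(y,r^{\prime})\lesssim A_{2}(y,r)\lesssim A_{2}(x,2r)$.

By the Vitali lemma, $B\cap\{\rho>0\}$ is covered by balls $B_{i}=B(x_{i},\rho(x_{i})/20)$ with $x_{i}\in B$ and with the balls $\frac{1}{5}B_{i}$ disjoint. Since $\rho$ is $1$-Lipschitz, the balls $3B_{i}$ have bounded overlap, and $B(y,\rho(y)/20)\subset3B_{i}$ for $y\in B_{i}$. So with
\begin{equation*}
S^{\rho}\nu(y)\equiv\sup\big\{S_{t}\nu(y):t\geq\max(t_{0},\rho(y)/20)\big\}
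\end{equation*}
we have on $B$,
\begin{equation*}
\sup_{t\geq t_{0}}S_{t}\nu\leq S^{\rho}\nu+2\sup_{i}\one_{B_{i}}\sup_{t\geq t_{0}}S_{t}(\one_{3B_{i}}\nu).
\end{equation*}
The ball $3B_{i}$ has radius less than one, and $A_{2}(6B_{i})\leq\lambda$ by \eqref{rho}. By the definition of $\mathfrak{N}$, the last term has norm at most $C_{n}\sqrt{\lambda}\,\mathfrak{N}\Vert f\Vert_{L^{2}(\sigma)}$ in $L^{2}(\omega)$. We now fix $\lambda=\lambda(n)$ with $C_{n}\sqrt{\lambda}\leq\frac{1}{2}$. It remains to prove
\begin{equation}
\Vert S^{\rho}\nu\Vert_{L^{2}(\one_{B}\omega)}\lesssim\Vert f\Vert_{L^{2}(\sigma)},\label{goal}
\end{equation}
for then $\mathfrak{N}\leq C+\frac{1}{2}\mathfrak{N}$.

\subsection{The flat corona decomposition}

We use four more parameters, all depending only on $n$. The number $\Lambda$ is large and $\theta,\eta$ are small, as required in the next section, and $\varepsilon$ is then given by Lemma \ref{flat}. Put $N=50n$, and let $\ell_{0}$ be the largest power of two with $\Lambda N\ell_{0}\leq\frac{1}{100}$. For a cube $Q$ with center $c_{Q}$ set $B_{Q}=B(c_{Q},N\ell(Q))$.

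Let $\mathcal{S}$ be the finite family of dyadic cubes $Q$ with $t_{0}\leq\ell(Q)\leq\ell_{0}$ that contain a point $y\in B$ with $\rho(y)\leq20\ell(Q)$. If $Q\in\mathcal{S}$ and $\ell(Q)<\ell_{0}$, then the parent of $Q$ is in $\mathcal{S}$. By \eqref{upper} and \eqref{rho},
\begin{equation}
A_{2}(B_{Q})\approx A_{2}(2B_{Q})\approx1,\qquad Q\in\mathcal{S}.\label{saturated}
\end{equation}

Call $Q\in\mathcal{S}$ \emph{flat} if $B_{Q}$ is $(\Lambda,\varepsilon)$-flat, and let $\mathcal{B}$ be the family of remaining cubes in $\mathcal{S}$. A point lies in boundedly many balls $B_{Q}$ of each size. So Lemma \ref{packing}, with $R_{0}=\frac{1}{2}$, shows that $\sum_{Q\in\mathcal{B}}\one_{B_{Q}}\lesssim1$. Let $\mathcal{F}$ consist of the flat cubes $F$ such that either $\ell(F)=\ell_{0}$ or the parent of $F$ is in $\mathcal{B}$. Then
\begin{equation}
\sum_{Q\in\mathcal{B}}\one_{3Q}+\sum_{F\in\mathcal{F}}\one_{3F}\lesssim1.\label{overlap}
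\end{equation}
For $F\in\mathcal{F}$, the \emph{corona} $\mathcal{C}_{F}$ consists of the cubes $Q\in\mathcal{S}$, $Q\subset F$, such that every dyadic $P$ with $Q\subset P\subset F$ is flat. Each flat cube lies in exactly one corona. Put
\begin{equation*}
h_{F}(x)\equiv\min_{Q\in\mathcal{C}_{F}}\big(\ell(Q)+\dist(x,Q)\big),\qquad S_{F}\nu(x)\equiv\sup_{t\geq h_{F}(x)}S_{t}\nu(x).
\end{equation*}

We claim that on $B$,
\begin{equation}
S^{\rho}\nu\lesssim\Vert\nu\Vert+\sum_{Q\in\mathcal{B}}\frac{|\nu|(3Q)}{\ell(Q)^{d}}\one_{Q}+\sum_{F\in\mathcal{F}}\one_{F}\,S_{F}(\one_{3F}\nu).\label{pointwise}
\end{equation}
Indeed, let $t\geq\max(t_{0},\rho(y)/20)$. If $t>\ell_{0}$, then $S_{t}\nu(y)\lesssim\Vert\nu\Vert$. Otherwise the dyadic cube $Q\ni y$ with $t\leq\ell(Q)<2t$ is in $\mathcal{S}$, and $S_{t}\nu(y)\lesssim|T_{\ell(Q)}\nu(y)|+M_{\ell(Q)}\nu(y)$. The last term is dominated by the term of \eqref{pointwise} belonging to $Q$ or to its corona. Next write
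\begin{equation*}
T_{\ell(Q)}=T_{\ell_{0}}+\sum_{P\in\mathcal{S}:\ Q\subsetneqq P}\big(T_{\ell(P)/2}-T_{\ell(P)}\big).
\end{equation*}
A cube $P\in\mathcal{B}$ contributes $O(\ell(P)^{-d}|\nu|(3P))$. The cubes $P$ in a given corona $\mathcal{C}_{F}$ form a chain $P_{0}\subset\dots\subset F$, and together they contribute $(T_{\ell(P_{0})/2}-T_{\ell(F)})(\one_{3F}\nu)(y)$. This is $O(S_{F}(\one_{3F}\nu)(y))$, because $\ell(P_{0})\geq h_{F}(y)$. This proves \eqref{pointwise}.

By Cauchy-Schwarz, \eqref{upper} and \eqref{overlap}, the first two terms on the right of \eqref{pointwise} have norm $O(\Vert f\Vert_{L^{2}(\sigma)})$ in $L^{2}(\one_{B}\omega)$. Using \eqref{overlap} once more, we see that \eqref{goal} follows from the next proposition.

\begin{proposition}[Corona estimate]
\label{corona}If $F\in\mathcal{F}$ and $f$ is supported in $3F$, then
\begin{equation*}
\Vert S_{F}(f\sigma)\Vert_{L^{2}(\one_{F}\omega)}\lesssim\Vert f\Vert_{L^{2}(\sigma)}.
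\end{equation*}
\end{proposition}

\section{The corona estimate}

Fix $F$ and write $h=h_{F}$. This function is positive and $1$-Lipschitz. For $Q\in\mathcal{C}_{F}$, let $\alpha_{Q},\beta_{Q},L_{Q}$ be the data of the flat ball $B_{Q}$. Lemma \ref{flat}(1), applied to $2B_{Q}$, and \eqref{saturated} give
\begin{equation}
\alpha_{Q}\beta_{Q}\approx1,\qquad Q\in\mathcal{C}_{F},\label{product}
\end{equation}
with constants independent of $\Lambda,\theta,\eta$. The individual factors $\alpha_{Q}$ and $\beta_{Q}$ may vary greatly within the corona.

The proposition is invariant under rescaling and under $(u,v)\mapsto(cu,v/c)$. So we assume that $F=[0,1)^{n}$ and $\alpha_{F}=\beta_{F}\approx1$. Let $R=(8N+1)F$. Every ball used below lies in a dilate of $R$ by a factor depending only on $n$, and we take $\Lambda$ so large that the doubles of these balls lie in $\frac{\Lambda}{2}B_{F}$. By Lemma \ref{flat}(4) and \eqref{pot1}, such a ball $B^{\prime}$ of radius $r$ has $|B^{\prime}|_{\sigma}+|B^{\prime}|_{\omega}\lesssim r^{d-1}$. Consequently the measures $\sigma^{\prime}=\sigma+dx$ and $\omega^{\prime}=\omega+dx$ still satisfy
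\begin{equation}
|B^{\prime}|_{\sigma^{\prime}}|B^{\prime}|_{\omega^{\prime}}\lesssim r^{2d}.\label{upper'}
\end{equation}

\subsection{The approximating surface}

Let $\mathcal{W}$ be the family of maximal dyadic cubes $I\subset R$ with $\ell(I)\leq\frac{1}{40n}\inf_{I}h$. It is a finite partition of $R$, and $\ell(I)\approx h$ on $\overline{I}$. Call $I\in\mathcal{W}$ \emph{positive} if $u>0$ on more than half of $I$. Let $D$ be the interior of the union of the closures of the positive cubes, and let $\Sigma=\partial D$.

We say that $Q\in\mathcal{C}_{F}$ is \emph{adapted} to a ball $B(x,r)\subset R$ if
\begin{equation*}
h(x)\leq r,\qquad\dist(x,Q)\leq r,\qquad\frac{r}{2N}\leq\ell(Q)\leq r.
\end{equation*}

\begin{lemma}
\label{sides}If $Q$ is adapted to $B(x,r)$, then
\begin{equation*}
B(x,r)\cap\{L_{Q}>r/10\}\subset D,\qquad B(x,r)\cap\{L_{Q}<-r/10\}\subset\mathbb{R}^{n}\setminus\overline{D}.
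\end{equation*}
\end{lemma}

\begin{proof}
Let $y\in B(x,r)$ with $|L_{Q}(y)|>r/10$. We first show that $h(y)\geq r/(400N)$. If not, some $P\in\mathcal{C}_{F}$ has $\ell(P)+\dist(y,P)<r/(400N)$, and so $B_{P}\subset B(c_{P},r/100)\subset B(y,r/40)$. Then \eqref{saturated}, \eqref{mono}, Lemma \ref{flat}(2) and \eqref{product} give
\begin{equation*}
1\lesssim A_{2}(B_{P})\lesssim A_{2}(c_{P},r/100)\lesssim A_{2}(y,r/40)\lesssim\eta,
\end{equation*}
which is false for small $\eta$.

We also have $h(y)\leq2r$. So the cube $I\in\mathcal{W}$ containing $y$ satisfies $\ell(I)\gtrsim r$ and $\diam I\leq r/20$, and $|L_{Q}|\geq r/20$ on $I$. By Lemma \ref{flat}(3), with $\theta$ small, $I$ is positive if $L_{Q}(y)>0$ and is not positive if $L_{Q}(y)<0$. The two sets in the statement are open, and the lemma follows.
\end{proof}

\begin{lemma}
\label{surface}We have
\begin{gather}
\dist(x,\Sigma)\lesssim h(x),\qquad x\in3F,\label{near}\\
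|B(y,h(y)/2)|_{\sigma^{\prime}}\,|B(y,h(y)/2)|_{\omega^{\prime}}\approx h(y)^{2d},\qquad y\in\Sigma.\label{reverse}
\end{gather}
Moreover $\diam\Sigma\approx1$, and $D$ satisfies the hypotheses of Theorem \ref{david} with $C_{0}\lesssim1$.
\end{lemma}

\begin{proof}
Given $x\in3F$, let $Q$ attain the minimum defining $h(x)$, and let $z\in B_{Q}$ be a zero of $L_{Q}$. Then $Q$ is adapted to $B(z,2N\ell(Q))\subset R$. By Lemma \ref{sides} this ball meets both $D$ and its exterior, and so it meets $\Sigma$. This proves \eqref{near}.

Now let $y\in\Sigma$. Then $y$ lies in the closure of a positive cube. It also lies on $\partial R$ or in the closure of a cube of $\mathcal{W}$ that is not positive. These cubes have side length $\approx h(y)$, which yields corkscrew balls in $B(y,r)$ for $r\lesssim h(y)$. If $h(y)\geq\frac{1}{2}$, this covers all $r\leq\diam R$, and the lower bound in \eqref{reverse} is supplied by Lebesgue measure.

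Suppose instead that $h(y)<\frac{1}{2}$, so that $y\in2F$, and let $h(y)\leq r\leq1$. Take a cube attaining $h(y)$, and let $Q$ be the largest cube of $\mathcal{C}_{F}$ that contains it and has $\ell(Q)\leq r$. Then $Q$ is adapted to $B(y,r)$. Since $y\in\Sigma$, Lemma \ref{sides} forces $|L_{Q}(y)|\leq r/10$. The same lemma shows that the balls $B(y\pm\frac{r}{2}\nabla L_{Q},\frac{r}{8})$ are corkscrew balls. Those for $r=1$ also serve for $1\leq r\leq\diam R$, and in particular $\diam\Sigma\approx1$. Taking $r=h(y)$, we get the lower bound in \eqref{reverse} from Lemma \ref{flat}(1) and \eqref{product}. In both cases the upper bound is \eqref{upper'}.

It remains to bound the area. The set $\Sigma$ lies in the union of the boundaries of the cubes of $\mathcal{W}$, and boundedly many of these meet $B(y,h(y)/2)$. So $\cH(\Sigma\cap B(y,r))\lesssim r^{d}$ for $r\leq h(y)/2$. For larger $r$, use the Besicovitch theorem to cover $\Sigma\cap B(y,r)$ by balls $B_{j}=B(y_{j},h(y_{j})/2)$ with centers in this set and with bounded overlap. They lie in $B(y,3r)$. By \eqref{reverse}, Cauchy-Schwarz and \eqref{upper'},
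\begin{equation*}
\cH(\Sigma\cap B(y,r))\lesssim\sum_{j}h(y_{j})^{d}\lesssim\sum_{j}\sqrt{|B_{j}|_{\sigma^{\prime}}|B_{j}|_{\omega^{\prime}}}\lesssim\sqrt{|B(y,3r)|_{\sigma^{\prime}}|B(y,3r)|_{\omega^{\prime}}}\lesssim r^{d}.\qedhere
\end{equation*}
\end{proof}

\subsection{The $A_{2}$ weight and the Carleson embeddings}

For $y\in\Sigma$ define
\begin{equation*}
w(y)\equiv\frac{|B(y,h(y)/2)|_{\sigma^{\prime}}}{h(y)^{d}},\qquad\text{so that}\qquad w(y)^{-1}\approx\frac{|B(y,h(y)/2)|_{\omega^{\prime}}}{h(y)^{d}}
\end{equation*}
by \eqref{reverse}. We identify $w^{\pm1}$ with the measures $w^{\pm1}d\cH$ on $\Sigma$. For $x\in3F$ put $B_{x}=B(x,C_{1}h(x))$ and $\Delta_{x}=\Sigma\cap B_{x}$. By \eqref{near} we can fix $C_{1}=C_{1}(n)\geq1$ so that $\cH(\Delta_{x})\approx h(x)^{d}$.

\begin{lemma}
\label{weight}The weight $w$ belongs to $A_{2}(\Sigma,\cH)$, with constant $\lesssim1$. If $g\geq0$ on $3F$ and $G\geq0$ on $\Sigma$ satisfy $g(x)\leq\inf_{\Delta_{x}}G$ for all $x\in3F$, then
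\begin{equation}
\int_{3F}g^{2}d\sigma\lesssim\int_{\Sigma}G^{2}w\,d\cH,\qquad\int_{3F}g^{2}d\omega\lesssim\int_{\Sigma}G^{2}w^{-1}d\cH.\label{embedding}
\end{equation}
\end{lemma}

\begin{proof}
If $|y-z|<h(y)/2$, then $h(y)\approx h(z)$ and $|y-z|<h(z)$. So Fubini's theorem and the area bound give
\begin{equation}
|\Sigma\cap B(x,r)|_{w}\lesssim|B(x,3r)|_{\sigma^{\prime}},\qquad|\Sigma\cap B(x,r)|_{w^{-1}}\lesssim|B(x,3r)|_{\omega^{\prime}},\qquad r\geq h(x)/2.\label{fubini}
\end{equation}
Together with \eqref{upper'}, this is the $A_{2}$ condition for balls with $x\in\Sigma$ and $r\geq h(x)/2$. For smaller balls, \eqref{upper'} applied to $B(x,2h(x))$ gives $w(y)w(y^{\prime})^{-1}\lesssim1$ for all $y,y^{\prime}\in\Sigma\cap B(x,h(x)/2)$. Thus $w\in A_{2}$.

For $x\in3F$, by \eqref{upper'}, Cauchy-Schwarz and \eqref{fubini},
\begin{equation*}
|5B_{x}|_{\sigma^{\prime}}|5B_{x}|_{\omega^{\prime}}\lesssim\cH(\Delta_{x})^{2}\leq|\Delta_{x}|_{w}|\Delta_{x}|_{w^{-1}}\lesssim|\Delta_{x}|_{w}|5B_{x}|_{\omega^{\prime}}.
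\end{equation*}
Hence $|5B_{x}|_{\sigma}\lesssim|\Delta_{x}|_{w}$. Given $s>0$, choose points $x_{j}\in\{g>s\}$ such that the balls $B_{x_{j}}$ are disjoint and the balls $5B_{x_{j}}$ cover $\{g>s\}$. Since $G>s$ on each $\Delta_{x_{j}}$, we obtain $|\{g>s\}|_{\sigma}\lesssim|\{G>s\}|_{w}$. This gives the first inequality in \eqref{embedding}. The second is symmetric.
\end{proof}

Now let $\nu=f\sigma$ with $f$ supported in $3F$, and put
\begin{equation*}
T_{\natural}\nu(y)\equiv\sup_{t\geq h(y)}|T_{t}\nu(y)|,\qquad M_{\natural}\nu(y)\equiv\sup_{t\geq h(y)}M_{t}\nu(y).
\end{equation*}
If $y\in\Delta_{x}$ and $t\geq h(x)$, then $t^{\prime}=(C_{1}+1)t\geq h(y)$ and $B(x,t)\subset B(y,t^{\prime})$. So \eqref{shift} gives $S_{F}\nu(x)\lesssim T_{\natural}\nu(y)+M_{\natural}\nu(y)$. By \eqref{embedding}, Proposition \ref{corona} is reduced to the two inequalities
\begin{equation}
\Vert M_{\natural}\nu\Vert_{L^{2}(w^{-1})}\lesssim\Vert f\Vert_{L^{2}(\sigma)},\qquad\Vert T_{\natural}\nu\Vert_{L^{2}(w^{-1})}\lesssim\Vert M_{\natural}\nu\Vert_{L^{2}(w^{-1})}.\label{two}
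\end{equation}

\subsection{The maximal term}

Let $M_{\Sigma}$ be the uncentered Hardy-Littlewood operator on $(\Sigma,\cH)$. It is bounded on $L^{2}(w)$ and on $L^{2}(w^{-1})$, by Muckenhoupt's theorem on spaces of homogeneous type. Sweep $|\nu|$ onto $\Sigma$ by setting
\begin{equation*}
H(z)\equiv\int\frac{\one_{\Delta_{x}}(z)}{\cH(\Delta_{x})}\,d|\nu|(x).
\end{equation*}
If $y\in\Sigma$, $t\geq h(y)$ and $x\in B(y,t)\cap3F$, then $h(x)\leq2t$, so $\Delta_{x}\subset B(y,Ct)$. Hence $M_{\natural}\nu\lesssim M_{\Sigma}H$ on $\Sigma$. For $\psi\geq0$, the average of $\psi$ over $\Delta_{x}$ is at most $C\inf_{\Delta_{x}}M_{\Sigma}\psi$. So Cauchy-Schwarz and \eqref{embedding} give
\begin{equation*}
\int_{\Sigma}H\psi\,d\cH\lesssim\Vert f\Vert_{L^{2}(\sigma)}\Vert M_{\Sigma}\psi\Vert_{L^{2}(w)}\lesssim\Vert f\Vert_{L^{2}(\sigma)}\Vert\psi\Vert_{L^{2}(w)}.
\end{equation*}
By duality $\Vert H\Vert_{L^{2}(w^{-1})}\lesssim\Vert f\Vert_{L^{2}(\sigma)}$, and the first inequality in \eqref{two} follows.

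\subsection{The singular term}

Here we use the good-$\lambda$ argument of Coifman and Fefferman \cite{CoFe}. The function $T_{\natural}\nu$ is bounded and lower semicontinuous. For $s>0$ and small $\gamma>0$ let
\begin{equation*}
O=\{y\in\Sigma:T_{\natural}\nu(y)>s\},\qquad E=\{y\in\Sigma:T_{\natural}\nu(y)>2s,\ M_{\natural}\nu(y)\leq\gamma s\}.
\end{equation*}

Suppose first that $O\neq\Sigma$. Cover $O$ by sets $\Delta_{j}=\Sigma\cap B(y_{j},r_{j})$ with bounded overlap, where $y_{j}\in O$ and $2r_{j}=\dist(y_{j},\Sigma\setminus O)$. Choose $y_{j}^{\prime}\in\Sigma\setminus O$ at distance $2r_{j}$ from $y_{j}$. Let $y\in E\cap\Delta_{j}$. If $t\geq\max(h(y),r_{j})$, then $4t\geq h(y_{j}^{\prime})$, and \eqref{shift} gives
\begin{equation*}
|T_{t}\nu(y)|\leq|T_{4t}\nu(y_{j}^{\prime})|+C\gamma s\leq\tfrac{3}{2}s.
\end{equation*}
Thus $h(y)<r_{j}$, and $|(T_{t}-T_{r_{j}})\nu(y)|>s/2$ for some $t<r_{j}$. With $\nu_{j}=\one_{B(y_{j},2r_{j})}\nu$, it follows that
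\begin{equation*}
\sup_{t>0}|T_{t}\nu_{j}(y)|>\frac{s}{4},\qquad\Vert\nu_{j}\Vert\leq(3r_{j})^{d}M_{\natural}\nu(y)\lesssim\gamma sr_{j}^{d}.
\end{equation*}
So \eqref{weak} gives $\cH(E\cap\Delta_{j})\lesssim\gamma\cH(\Delta_{j})$. If instead $O=\Sigma$ and $E\neq\emptyset$, then $\Vert\nu\Vert\lesssim\gamma s$, and \eqref{weak} gives $\cH(E)\lesssim\gamma\cH(\Sigma)$ directly.

Since $w^{-1}\in A_{2}\subset A_{\infty}$, in both cases $|E|_{w^{-1}}\lesssim\gamma^{c}|O|_{w^{-1}}$ with $c=c(n)>0$. Integrating against $s\,ds$ and choosing $\gamma$ small proves the second inequality in \eqref{two}. This completes the proofs of Proposition \ref{corona} and of \eqref{local ineq}. The converse statement in Theorem \ref{local} is proved in the Appendix.

\section{Conclusion of the proofs}

In this section $\sigma=\omega^{+}$ and $\omega=\omega^{-}$, and by scaling we take $\delta=1$. Let $u$ and $v$ be the Green functions of $\Omega^{+}$ and $\Omega^{-}$ with poles $p^{+}$ and $p^{-}$, extended by zero. They exist because each complement contains a ball. After modification on a null set, they are subharmonic and locally bounded away from the poles, and
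\begin{equation*}
\Delta u=\sigma-\delta_{p^{+}},\qquad\Delta v=\omega-\delta_{p^{-}},\qquad uv=0\ \text{ almost everywhere}.
\end{equation*}
Both measures are supported at distance at least one from both poles.

\subsection{Passage to arbitrary domains}

Exhaust $\Omega^{\pm}$ by increasing sequences of smooth bounded domains containing $p^{\pm}$. Their Green functions $u_{j},v_{j}$ form two-phase pairs in $\mathbb{R}^{n}\setminus\{p^{+},p^{-}\}$, and increase to $u,v$ almost everywhere. Hence their harmonic measures $\sigma_{j},\omega_{j}$ converge weakly to $\sigma,\omega$.

Let $B$ be a ball such that $3B$ contains neither pole. We claim that for $f$ supported in $B$,
\begin{equation}
\Big\Vert\sup_{t>0}S_{t}(f\sigma)\Big\Vert_{L^{2}(\one_{B}\omega)}\lesssim\sqrt{A_{2}(3B)}\,\Vert f\Vert_{L^{2}(\sigma)}.\label{local general}
\end{equation}
By monotone convergence and density, it suffices to consider $f\in C_{c}(B)$ and a maximum over finitely many $t$. We may also replace $M_{t}\nu(y)$ by $t^{-d}\int(1-\chi(|x-y|/2t))\,d|\nu|(x)$, which lies between $M_{t}\nu(y)$ and $2^{d}M_{2t}\nu(y)$. The resulting maxima for $f\sigma_{j}$ converge locally uniformly to that for $f\sigma$. Moreover $\limsup_{j}|2B|_{\sigma_{j}}|2B|_{\omega_{j}}\leq|3B|_{\sigma}|3B|_{\omega}$. So \eqref{local general} follows from \eqref{local ineq}.

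In the same way, applying \eqref{mono} with $R/2$ in place of $R$, we see that \eqref{mono} holds for $(\sigma,\omega)$ whenever $B(z,R)$ contains neither pole. A ball of radius less than $\frac{1}{4}$ that meets the support of $\omega$ has its center at distance at least $\frac{3}{4}$ from the poles. Since the total masses are at most one, we conclude that
\begin{equation}
A_{2}(B)\lesssim1\qquad\text{for every ball }B\subset\mathbb{R}^{n}.\label{global A2}
\end{equation}

\begin{proof}[Proof of \eqref{main ineq}]
Choose balls $B_{i}$ of radius $\frac{1}{4}$, centered on the support of $\omega$ and with bounded overlap, such that the balls $\frac{1}{2}B_{i}$ cover this support. On $\frac{1}{2}B_{i}$ we have $S_{t}(f\sigma)\leq S_{t}(\one_{B_{i}}f\sigma)+C\Vert f\Vert_{L^{1}(\sigma)}$ for all $t$. Now apply \eqref{local general} and sum in $i$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{hellinger}]
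The growth bound follows from $|B|_{\mu}\leq\sqrt{|B|_{\sigma}|B|_{\omega}}$ and \eqref{global A2}. The measure $\mu$ is carried by a set on which $\sigma=k\mu$ and $\omega=k^{-1}\mu$, with $0<k<\infty$. So \eqref{main ineq} shows that $g\mapsto T_{\ast}(g\mu)$ is bounded on $L^{2}(k^{-1}\mu)$. Interchanging the domains, we see that it is bounded on $L^{2}(k\mu)$. Now linearize the supremum and interpolate with change of measure \cite{StWe}.
\end{proof}

\subsection{Principal values}

Let $E$ be a Borel set on which $\sigma$ and $\omega$ are mutually absolutely continuous, and off which $\omega$ is singular to $\sigma$. By the two-phase theorem (\cite{Bis} for $n=2$, and \cite{AzMoToVo} for $n\geq3$), the measure $\one_{E}\omega$ is absolutely continuous with respect to $\cH$ restricted to a $d$-rectifiable set. On such a set, the principal value of $T\nu$ exists $\cH$-almost everywhere for every finite measure $\nu$; see \cite{Tol2}. So it remains to treat the complement of $E$.

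\begin{lemma}
For $\omega$-almost every $x\notin E$ we have $\lim_{r\rightarrow0}A_{2}(x,r)=0$.
\end{lemma}

\begin{proof}
For $\omega$-almost every $x\notin E$ we have $|B(x,r)|_{\sigma}/|B(x,r)|_{\omega}\rightarrow0$. By \eqref{mono}, the ratio $A_{2}(x,r)$ either tends to zero or is bounded below for small $r$. So if the lemma fails, there are $c,r_{0}>0$ and a set $X$ with $|X|_{\omega}>0$ such that, for $x\in X$,
\begin{equation*}
A_{2}(x,r)\geq c\ \text{ for }r\leq r_{0},\qquad\text{and}\qquad M_{r}\omega(x)\rightarrow\infty\ \text{ as }r\rightarrow0.
\end{equation*}
Let $s>(8/r_{0})^{d}$. For $x\in X$, let $r_{x}$ be the largest power of two with $M_{r_{x}}\omega(x)>s$. Then $r_{x}\leq r_{0}$ and $|B(x,8r_{x})|_{\omega}\lesssim sr_{x}^{d}$, whence $|B(x,r_{x})|_{\sigma}\gtrsim cr_{x}^{d}/s$. Also $M\omega>2^{-d}s$ on $B(x,r_{x})$. Choose disjoint balls $B(x_{j},r_{x_{j}})$ whose fivefold dilates cover $X$. Then
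\begin{equation*}
|\{M\omega>2^{-d}s\}|_{\sigma}\gtrsim\frac{c}{s}\sum_{j}r_{x_{j}}^{d}\gtrsim\frac{c\,|X|_{\omega}}{s^{2}}
\end{equation*}
for all large $s$. Thus $M\omega\notin L^{2}(\sigma)$, contradicting \eqref{main ineq} with the domains interchanged.
\end{proof}

Let $X_{0}$ be the set of points in the support of $\omega$ at which $A_{2}(x,r)\rightarrow0$. Let $\operatorname{osc}(y)$ be the difference between the upper and lower limits, as $t\rightarrow0$, of the sharp truncations of $T(f\sigma)(y)$. It depends only on $f\sigma$ near $y$, so $\operatorname{osc}\leq2T_{\ast}(\one_{B}f\sigma)$ on any ball $B$. Given $\gamma>0$, use the Besicovitch theorem to cover $X_{0}$ by balls $B_{j}$ of radius at most $\frac{1}{4}$, centered in $X_{0}$, with bounded overlap and with $A_{2}(3B_{j})\leq\gamma$. By \eqref{local general},
\begin{equation*}
\int_{X_{0}}\operatorname{osc}^{2}d\omega\lesssim\gamma\Vert f\Vert_{L^{2}(\sigma)}^{2}.
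\end{equation*}
Letting $\gamma\rightarrow0$ completes the proof of Theorem \ref{main}.

\subsection{The Sobolev inequality}

By Newton's theorem $\mathbf{K}_{t}=\mathbf{K}\ast\varphi_{t}$. Put $\mathbf{U}_{t}=\nabla(u\ast\varphi_{t})$. Then $\mathbf{U}_{t}=\mathbf{K}_{t}\ast(\sigma-\delta_{p^{+}})$. Indeed, this holds for the compactly supported functions $u_{j}$, and it passes to the limit because $\mathbf{K}_{t}$ is continuous and vanishes at infinity. For $i\in\mathbb{Z}$ set
\begin{equation*}
\mathbf{K}^{i}\equiv\mathbf{K}_{2^{-i-1}}-\mathbf{K}_{2^{-i}},\qquad\mathbf{C}_{i}g(y)\equiv\int\mathbf{K}^{i}(y-x)\,[g(x)-g(y)]\,d\sigma(x).
\end{equation*}
For $t=2^{-j}\leq1$ and $y$ in the support of $\omega$, formula \eqref{trace} now reads
\begin{equation}
\mathbf{R}g=\mathbf{K}_{t}\ast(g\sigma)-g\,\mathbf{U}_{t}+\sum_{i\geq j}\mathbf{C}_{i}g.\label{split}
\end{equation}

We need two estimates. First, by Cauchy-Schwarz and \eqref{global A2},
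\begin{equation}
\sum_{P\in\mathcal{D}_{k}}|3P|_{\omega}\sup_{3P}M_{2^{-i}}(g\sigma)^{2}\lesssim\Vert g\Vert_{L^{2}(\sigma)}^{2},\qquad k\geq i.\label{single}
\end{equation}
Second, write $Q^{\ast}=40nQ$, and fix $k_{0}$ with $2^{k_{0}}\geq1000n$. For a dyadic cube $Q$ with $\ell(Q)=t\leq2^{-k_{0}}$,
\begin{equation}
|9Q|_{\omega}\sup_{2Q}\big(|\mathbf{U}_{t}|+t|\nabla\mathbf{U}_{t}|\big)^{2}\lesssim|Q^{\ast}|_{\sigma}.\label{green}
\end{equation}
To see this, we may assume $|9Q|_{\omega}>0$. Let $B=B(c_{Q},10nt)$, so that $5B$ contains neither pole. By Lemma \ref{potential} and \eqref{global A2}, the left side of \eqref{green} is at most a constant times
\begin{equation*}
t^{d}b(B)a(B)^{2}\lesssim|2B|_{\sigma}\,a(2B)b(2B)\lesssim|2B|_{\sigma}A_{2}(4B)\lesssim|Q^{\ast}|_{\sigma}.
\end{equation*}

Let $g$ be bounded and Lipschitz. By \eqref{single}, $\Vert\mathbf{C}_{i}g\Vert_{L^{2}(\omega)}\lesssim2^{-i}\Vert\nabla g\Vert_{\infty}$, even with absolute values inside the integral. This proves the absolute convergence in Theorem \ref{sobolev} and justifies \eqref{split}. By \eqref{green}, $\Vert g\mathbf{U}_{t}\Vert_{L^{2}(\omega)}\lesssim\Vert g\Vert_{L^{2}(\sigma)}+t\Vert\nabla g\Vert_{\infty}$. Letting $t\rightarrow0$ in \eqref{split} and using \eqref{main ineq}, we obtain
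\begin{equation}
\Vert\mathbf{R}g\Vert_{L^{2}(\omega)}\lesssim\Vert g\Vert_{L^{2}(\sigma)}.\label{R L2}
\end{equation}

Next we decompose $f$. For $k\geq k_{0}$, let $\{\psi_{Q}\}_{Q\in\mathcal{D}_{k}}$ be a smooth partition of unity with $\psi_{Q}$ supported in $2Q$ and $|\nabla\psi_{Q}|\lesssim2^{k}$. Let $f_{Q}$ be the $\sigma$-average of $f$ over $Q^{\ast}$, or zero if $|Q^{\ast}|_{\sigma}=0$. Put
\begin{equation*}
f_{k}\equiv\sum_{Q\in\mathcal{D}_{k}}f_{Q}\psi_{Q},\qquad E_{k}^{2}\equiv\sum_{Q\in\mathcal{D}_{k}}\int_{Q^{\ast}}|f-f_{Q}|^{2}d\sigma,\qquad E_{k_{0}-1}\equiv\Vert f\Vert_{L^{2}(\sigma)}.
\end{equation*}
Each $Q^{\ast}$ lies in the triple of an ancestor of $Q$ of comparable size, so
\begin{equation}
\Vert f-f_{k}\Vert_{L^{2}(\sigma)}\lesssim E_{k},\qquad\sum_{k\geq k_{0}-1}4^{ks}E_{k}^{2}\lesssim\Vert f\Vert_{W^{s}(\sigma)}^{2}.\label{E}
\end{equation}
Let $g_{k_{0}}=f_{k_{0}}$, and for $j>k_{0}$ let
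\begin{equation*}
g_{j}=f_{j}-f_{j-1}=\sum_{Q\in\mathcal{D}_{j}}\sum_{P\in\mathcal{D}_{j-1}}(f_{Q}-f_{P})\psi_{Q}\psi_{P}.
\end{equation*}
If $\psi_{Q}\psi_{P}\not\equiv0$, then $Q^{\ast}\subset P^{\ast}$, and so $|f_{Q}-f_{P}|^{2}|Q^{\ast}|_{\sigma}\leq\int_{P^{\ast}}|f-f_{P}|^{2}d\sigma$. Hence for each $j\geq k_{0}$ there are numbers $\gamma_{Q}\geq0$ with
\begin{equation}
|g_{j}|+2^{-j}|\nabla g_{j}|\leq\sum_{Q\in\mathcal{D}_{j}}\gamma_{Q}\one_{2Q},\qquad\sum_{Q\in\mathcal{D}_{j}}\gamma_{Q}^{2}|Q^{\ast}|_{\sigma}\lesssim E_{j-1}^{2}.\label{atoms}
\end{equation}

Consider the seminorms given by $O_{k}(G)^{2}=\sum_{P\in\mathcal{D}_{k}}\inf_{c}\int_{3P}|G-c|^{2}d\omega$. They satisfy
\begin{equation}
O_{k}(G)\lesssim\Vert G\Vert_{L^{2}(\omega)},\qquad O_{k}(G)^{2}\lesssim4^{-k}\sum_{P\in\mathcal{D}_{k}}|3P|_{\omega}\sup_{3P}|\nabla G|^{2}.\label{O}
\end{equation}
We claim that
\begin{equation}
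O_{k}(\mathbf{R}g_{j})\lesssim(k-j+1)\,2^{j-k}E_{j-1},\qquad k\geq j\geq k_{0}.\label{decay}
\end{equation}
Apply \eqref{split} to $g_{j}$ with $t=2^{-j}$, and expand $\mathbf{K}_{t}=\sum_{i<j}\mathbf{K}^{i}$. The function $\Gamma=\sum_{Q\in\mathcal{D}_{j}}\gamma_{Q}\one_{4Q}$ has $\Vert\Gamma\Vert_{L^{2}(\sigma)}\lesssim E_{j-1}$, and by \eqref{atoms},
\begin{align*}
|\nabla\mathbf{K}^{i}\ast(g_{j}\sigma)|&\lesssim2^{i}M_{2^{-i}}(\Gamma\sigma),\qquad i<j,\\
2^{i}|\mathbf{C}_{i}g_{j}|+|\nabla\mathbf{C}_{i}g_{j}|&\lesssim2^{j}M_{2^{-i}}(\Gamma\sigma),\qquad i\geq j.
\end{align*}
We use \eqref{single}, together with the second bound in \eqref{O} for $i\leq k$ and the first for $i>k$. Up to a constant, the term with index $i$ contributes $2^{i-k}E_{j-1}$ if $i<j$, contributes $2^{j-k}E_{j-1}$ if $j\leq i\leq k$, and contributes $2^{j-i}E_{j-1}$ if $i>k$. Finally, if $P\in\mathcal{D}_{k}$, $Q\in\mathcal{D}_{j}$ and $3P$ meets $2Q$, then $3P\subset9Q$. So \eqref{green}, \eqref{atoms} and \eqref{O} give $O_{k}(g_{j}\mathbf{U}_{t})\lesssim2^{j-k}E_{j-1}$. Summing these bounds proves \eqref{decay}.

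Since $f=(f-f_{k})+\sum_{j=k_{0}}^{k}g_{j}$, the estimates \eqref{R L2}, \eqref{E} and \eqref{decay} yield
\begin{equation*}
2^{ks}O_{k}(\mathbf{R}f)\lesssim2^{ks}E_{k}+\sum_{j=k_{0}}^{k}(k-j+1)\,2^{-(1-s)(k-j)}\,2^{js}E_{j-1},\qquad k\geq k_{0}.
\end{equation*}
By Young's inequality and \eqref{E}, the right side has $\ell^{2}$ norm at most $C_{n,s}\Vert f\Vert_{W^{s}(\sigma)}$. The $L^{2}$ term and the terms with $k<k_{0}$ are controlled by \eqref{R L2}. This proves Theorem \ref{sobolev}.

\section{Appendix: necessity of the Muckenhoupt condition and of the exponent two}

Let $(u,v)$ be a two-phase pair in $2B$, where $B=B(0,r)$, and let $1<p<\infty$. Suppose that the operators $f\mapsto\mathbf{K}_{t}\ast(f\sigma)$ have norm at most $\mathfrak{N}_{p}$ from $L^{p}(\one_{B}\sigma)$ to $L^{p}(\one_{B}\omega)$. We borrow a device from \cite[Lemma 2.1]{LiShVoWi}. Testing on $\one_{B}$ and on the coordinate functions gives
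\begin{equation*}
\int_{B}\int_{B}(y-x)\cdot\mathbf{K}_{t}(y-x)\,d\sigma(x)\,d\omega(y)\lesssim r\,\mathfrak{N}_{p}\,|B|_{\sigma}^{1/p}|B|_{\omega}^{1/p^{\prime}}.
\end{equation*}
As $t\rightarrow0$, the integrand increases to $c_{n}|x-y|^{1-d}\gtrsim r^{1-d}$ off the diagonal. The measure $\sigma$ has no atoms, because $u$ is locally bounded. Therefore
\begin{equation}
|B|_{\sigma}^{1/p^{\prime}}|B|_{\omega}^{1/p}\lesssim\mathfrak{N}_{p}\,r^{d}.\label{Ap}
\end{equation}
Smooth truncations are averages of sharp ones, so the case $p=2$ proves the last statement of Theorem \ref{local}.

Now let $\Omega^{+}$ and $\Omega^{-}$ be complementary planar sectors, times $\mathbb{R}^{n-2}$, with angles $(1+\tau)\pi$ and $(1-\tau)\pi$. Near the origin, their Green functions are comparable to a two-phase pair that is homogeneous of degrees $(1+\tau)^{-1}$ and $(1-\tau)^{-1}$. Hence for small $r$,
\begin{equation*}
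|B(0,r)|_{\omega^{\pm}}\approx r^{d-1+\frac{1}{1\pm\tau}}.
\end{equation*}
If the Riesz transform is bounded from $L^{p}(\omega^{+})$ to $L^{p}(\omega^{-})$, then letting $r\rightarrow0$ in \eqref{Ap} gives
\begin{equation*}
1\leq\frac{1}{p^{\prime}(1+\tau)}+\frac{1}{p(1-\tau)}=1+\Big(\frac{1}{p}-\frac{1}{p^{\prime}}\Big)\tau+O(\tau^{2}).
\end{equation*}
For $p\neq2$ this is false when $\tau$ is small and of the appropriate sign. So Theorem \ref{main} fails in $L^{p}$ for every $p\neq2$, even for Lipschitz graphs with arbitrarily small constant.

\end{document}
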